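# The strong Arnold conjecture fails in cotangent bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed simply connected manifolds $L$ of arbitrarily large Lusternik–Schnirelmann category for which a Hamiltonian image of the zero section of $T^*L$ meets the zero section in exactly three points. This disproves the critical-number form of the Arnold conjecture for exact Lagrangians. We also determine the least number of transverse intersections for every closed connected manifold of dimension at least nine: it is the stable Morse number.

## 1. Introduction

Let $L$ be a closed connected manifold. Write $\operatorname{Crit}(L)$ for the least number of critical points of a smooth function on $L$, and $\operatorname{Morse}(L)$ for the least number among Morse functions. Let $\operatorname{cat}(L)$ be the least number of open sets, each contractible in $L$, that cover $L$. Thus $\operatorname{cat}(L)\le\operatorname{Crit}(L)$. Hamiltonian isotopies are compactly supported throughout.

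The following form of Arnold's conjecture is Conjecture 1.3 in Hirschi–Porcelli [HP].

**Conjecture.** *Let $L$ be a Lagrangian in a closed or Liouville symplectic manifold $(M,\omega)$, with $\omega\cdot\pi_2(M,L)=0$. Then $\#(L\cap\varphi(L))\ge \operatorname{Crit}(L)$ for every Hamiltonian diffeomorphism $\varphi$.*

Its transverse form predicts at least $\operatorname{Morse}(L)$ points. The basic case of both is the zero section of $T^*L$.

### Previous results

The cup-length of $L$ is a lower bound. This is due to Hofer [H1] and Laudenbach–Sikorav [LS] in cotangent bundles, and to Floer [F] and Hofer [H2], modulo 2, in general. Hirschi–Porcelli [HP] extended it to generalised cohomology theories. Further Floer-homotopical bounds are in [Bl, BB]. In cotangent bundles, Moyaux–Vandembroucq [MV] proved a bound by a stable version of the category. Rudyak–Oprea [RO] proved the conjecture for Hamiltonian fixed points on symplectically aspherical manifolds.

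In 2026 the unrestricted fixed-point conjectures were disproved [O1, O2, J, BK, JY], and Gong [Go] gave counterexamples for monotone Lagrangian tori. All these examples have spheres or discs of positive area. To our knowledge the conjecture above has remained open, even in cotangent bundles.

The *stable Morse number* $\operatorname{Morse}_{st}(L)$ is the least number of critical points of a Morse function on some $L\times\mathbb R^N$ that equals a nondegenerate quadratic form on $\mathbb R^N$ outside a compact set. Generating functions show that it bounds the number of transverse intersections in $T^*L$ from below [LS, Si, EG]. Damian [D] showed that it can be smaller than $\operatorname{Morse}(L)$. This gives examples with few intersections for the noncompact Lagrangian $L\times\mathbb R^N$ [DG]. It does not by itself give an embedded Lagrangian in $T^*L$.

### New results

**Theorem A.** *For every $r$ and all sufficiently large $n$, there are a closed simply connected $n$-manifold $L$ and a Hamiltonian diffeomorphism $\varphi$ of $T^*L$ with*
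$$\operatorname{Crit}(L)\ge\operatorname{cat}(L)>r,\qquad \#(L\cap\varphi(L))=3 .$$

So the conjecture is false, and no function of $\operatorname{Crit}(L)$ or $\operatorname{cat}(L)$ tending to infinity is a lower bound. The number three is optimal. If a simply connected $L$ admits only two intersection points, the cup-length bound over all fields forces $L$ to be a homotopy sphere.

**Theorem B.** *Let $L$ be any closed connected manifold of dimension at least 9. The least value of $\#(L\cap\varphi(L))$, over Hamiltonian diffeomorphisms of $T^*L$ with $\varphi(L)$ transverse to $L$, equals $\operatorname{Morse}_{st}(L)$.*

**Corollary C.** *In each dimension $n\ge9$ there is a sequence of closed manifolds whose Morse numbers tend to infinity while this least transverse intersection number stays bounded.*

Conjugating by a fibrewise dilation moves our isotopies into any neighbourhood of the zero section. The same intersection numbers are therefore attained for every Lagrangian embedding of these manifolds.

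### Method

A linear shear that fixes the zero section carries the graph of $d(f(x)-|v|^2)$ to the graph of $d(f(x)+|v|^2)$. Hence stable Morse theory can be carried out by Hamiltonian isotopies, using variables already present in $L$. To exploit this, we build a Thom space that has large category but behaves stably like a suspension. Its category is detected by McGibbon's consequence [Mc] of Miller's theorem on the Sullivan conjecture.

Realising a cone by one critical point, and collapsing arcs of a critical level, go back to Takens [T] and Cornea [C]. Stabilised Morse functions are inserted at the poles of rotating spheres in [O2]. Lemma 4.3 is a Lagrangian analogue of the merging of fixed points in [J, JY].

## 2. A Thom space of large category

We use the following theorem [Mc]: *if $P$ is a connected infinite loop space with torsion fundamental group and $Y$ is a finite nilpotent complex, then the space of based maps from $P$ to the profinite completion of $Y$ is weakly contractible.*

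**Proposition 2.1.** *For every $r\geq 1$ there is a quaternionic line bundle $E$ over a closed connected manifold $B$, with sphere bundle $p:S\to B$ and Thom space $K$, such that:*

*(a) there is a stable equivalence $S\simeq B\vee\Sigma^3B_+$ with first component $p$;*

*(b) there is a stable map $\Sigma^4B_+\to \operatorname{Th}(p^*E)$ whose composite with $\operatorname{Th}(p^*E)\to K$ is a stable equivalence;*

*(c) $\operatorname{cat}(K)>r$.*

*Proof.* **A universal bundle.** Let $\mathcal M$ be the component of the standard inclusion in the space of free maps $Sp(1)=S^3\to\Omega^\infty\Sigma^\infty S^3$. It is equivalent to a connected infinite loop space, and
$$\pi_i\mathcal M=\pi^s_{i-3}\oplus\pi_i^s\qquad (i\geq1).$$
The group $Sp(1)$ acts on $\mathcal M$ by translation in the source. Consider the principal bundle
$$P=\mathcal M\times S^\infty\longrightarrow B_\infty=P/Sp(1).$$
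Evaluation at $1\in Sp(1)$ gives a stable map $w:P_+\to S^3$ of degree $\pm1$ on each fibre.

It follows that the inclusion of a fibre in $P$ is an isomorphism on homotopy groups modulo finite groups. So all homotopy groups of $B_\infty$ are finite. We may therefore replace $B_\infty$ by a CW complex with finite skeleta, and $H^i(B_\infty;\mathbb Z)$ is finite for $i>0$. Let $E_\infty$ be the associated quaternionic line bundle.

**The sphere bundle of $E_\infty^{\oplus r}$ has no section.** A section is an equivariant map $P\to S^{4r-1}$. Restrict the action to $C_2=\{\pm1\}$, and let $Y$ be the functorial 2-completion of $S^{4r-1}$. It is a factor of the profinite completion. By McGibbon's theorem, the equivariant inclusion of constant maps $Y\to\operatorname{Map}(P,Y)$ is a weak equivalence. It therefore induces a weak equivalence on homotopy fixed points.

The section gives a fixed point of $\operatorname{Map}(P,Y)$, so $Y^{hC_2}$ is nonempty. Thus $Y_{hC_2}\to\mathbb{RP}^\infty$ has a section. This is impossible, because $H^*(Y_{hC_2};\mathbb F_2)=H^*(\mathbb{RP}^{4r-1};\mathbb F_2)$ is finite.

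**There is no section over some finite skeleton.** Let $\mathcal S_N$ be the set of homotopy classes of sections over the $N$-skeleton that extend over the $(N+1)$-skeleton. By obstruction theory, each fibre of $\mathcal S_N\to\mathcal S_{N-1}$ has at most $|H^N(B_\infty;\pi_NS^{4r-1})|$ elements. Hence all $\mathcal S_N$ are finite. If all were nonempty, their inverse limit would be nonempty, and homotopy extension would give a global section.

Choose a connected skeleton over which there is no section. Let $B$ be the double of a regular neighbourhood of this finite complex in Euclidean space. Then $B$ retracts onto the complex, and we let $E$ be the pullback of $E_\infty$. The bundle $E^{\oplus r}$ has no nowhere-zero section, and we still have $w:S_+\to S^3$.

**Proof of (c).** The universal quaternionic line bundle has contractible sphere bundle, so its zero section into its Thom space is a homotopy equivalence. Hence $E$ extends over $K$. If $\operatorname{cat}(K)\le r$, then $E$ is trivial on each of $r$ open sets covering $B$. A partition of unity then gives a nowhere-zero section of $E^{\oplus r}$, a contradiction.

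**Proof of (a) and (b).** By Leray–Hirsch, $p_+$ and $(p_+\wedge w)\circ\mathrm{diag}$ give a homology isomorphism $S_+\to B_+\vee\Sigma^3B_+$. This proves (a). The composite $K\to\Sigma S_+\to S^4$ is a Thom class in stable cohomotopy. The resulting Thom equivalences identify $\operatorname{Th}(p^*E)\to K$ with $\Sigma^4p_+$, which has a stable section by (a). This proves (b). ∎

## 3. Stable Morse theory

A *modification* of a function is a smooth function that agrees with it outside a compact set, the *support* of the modification. We put
$$Q(y)=-|y_-|^2+|y_+|^2,\qquad y=(y_-,y_+)\in\mathbb R^k\times\mathbb R^l=\mathbb R^m .$$
Corners are rounded without comment.

### Blocks

Cobordisms $W$ are compact. Their ends $\partial_\pm W$ may have boundary, in which case the side of $W$ is a product, and handle theory is used relative to the side. An *adapted* function maps $W$ to an interval, has the two ends as its extreme levels, is the interval coordinate on the side, and is regular along $\partial W$.

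Let $X$ be a complete gradient-like field for $f$: it vanishes on the critical set, and $Xf>0$ elsewhere. A *block* is a compact codimension-zero submanifold $N$ containing the critical set in its interior, whose boundary is the union of an entrance face $\partial_-N$ and an exit face $\partial_+N$. We require that orbits leaving $N$, in either time direction, never return, and that $f$ is unbounded along them. We use three standard observations.

* For large $C$, the orbit segments in $\{|f|\le C\}$ that meet $N$ form a cobordism $W$, with $(W,\partial_\pm W)\simeq(N,\partial_\pm N)$. Any other adapted function on $W$ gives a modification of $f$.
* Attaching $N$ to a collar along $\partial_-N$ gives a cobordism with an adapted function having the critical germs of $f$, up to an additive constant.
* The product $N\times D^k\times D^l$ is a block for $f+Q$, with entrance face $(\partial_-N\times D^k\cup N\times S^{k-1})\times D^l$.

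Let $\gamma:S^{d-1}\to\mathbb R$ have $0$ as a regular value, and set
$$q_\gamma(u)=|u|^2e^{-1/|u|^2}\gamma(u/|u|).$$
This is a smooth function on $\mathbb R^d$ whose only critical point is $0$. In polar coordinates $(\rho,\theta)$, use the field $\gamma\rho\,\partial_\rho+\nabla\gamma$, damped flatly at the origin. It shows that $D^d$ is a block for $q_\gamma$ with entrance face $\{\gamma\le0\}$.

**Lemma 3.1 (shrinking).** *Suppose either that $f=q_\gamma$ and $A=\{0\}$, or that $f$ is proper and Morse–Bott with critical set contained in $A=f^{-1}(0)$. There is a flow $\Phi_t$ such that, for any modification $g$ of $f+Q$, the function $e^{-t}g\circ\Phi_t$ is again a modification of $f+Q$. For large $t$ its support lies in any prescribed neighbourhood of $A\times0$.*

*Proof.* There is a complete field $\Xi$ with $\Xi f=f$ whose backward flow contracts compact sets towards $A$. In the first case take
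$$\Xi=\frac{|u|^2}{2(1+|u|^2)}\,u\cdot\partial_u.$$
In the second, patch half the Euler field of a Morse–Bott neighbourhood with $fX/(Xf)$. Let $\Phi_t$ be the flow of $\Xi+\frac12y\cdot\partial_y$. ∎

**Lemma 3.2 (one critical point for a cone).** *Let $Z=Z_0*S^{j-1}$, where $Z_0$ is a nonempty finite complex and $j\ge1$. There is an integer $e$, depending only on $Z_0$ and $j$, with the following property.*

*Let $W$ be a cobordism of dimension $n\ge2e+4$ with $W$ and $\partial_\pm W$ simply connected, and let $\psi:(CZ,Z)\to(W,\partial_-W)$ be a map. Then $W$ is a composite $W_1\cup_YW_2$ of cobordisms such that:*

*(a) $W_1$ has an adapted function with one critical point, whose Hessian has $j$ negative eigenvalues and at least one positive eigenvalue;*

*(b) $W_1\to W$ is equivalent, relative to $\partial_-W$, to $\partial_-W\cup_\psi CZ\to W$;*

*(c) $Y\to W_1$ and $W_2\to W$ are $(n-e-1)$-connected.*

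*If $\psi$ is an isomorphism on relative homology, then $W_2$ is a product.*

*Proof.* Embed $Z_0$ in a sphere, and choose $\gamma$ so that $\{\gamma\le0\}$ is a regular neighbourhood of it. The function $q_\gamma(u)-|v|^2$, with $v\in\mathbb R^j$, has a block $N$ with $(N,\partial_-N)\simeq(CZ,Z)$. Put $e=\dim N$.

By general position, $\psi$ is represented by an embedding of $N$ that meets $\partial W$ transversely and exactly in $\partial_-N\subset\operatorname{int}\partial_-W$. The normal bundle is trivial because $N$ is contractible. So the tubular neighbourhood $N\times D^{n-e}$ is a block for $q_\gamma(u)-|v|^2+|w|^2$. Let $W_1$ be its union with a collar of $\partial_-W$. This gives (a) and (b), and (c) is general position with respect to $N$.

In the last case, $H_*(W_2,Y)=H_*(W,W_1)=0$. Both $Y$ and $W_2$ are simply connected by (b) and (c), so the h-cobordism theorem applies. ∎

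### Two functions on a thickening of $K$

Take $B$ and $E$ from Proposition 2.1. Embed $B$ in a large sphere $S^{d-1}$ with normal bundle $E\oplus E''$, and put $E'=E''\oplus\mathbb R$. Then $S\subset S^{d-1}$ has a tubular neighbourhood $N_0=S\times_BD(E')$. Set
$$H=D(E)\times_BD(E'),\qquad V=D^d\cup_{N_0}H,\qquad \widehat V=V\cup\big(\partial V\times[0,\infty)\big).$$
Collapsing $D^d$ shows that $V\simeq K$. In particular $V$ is 3-connected. Let $J\subset\widehat V$ be the properly embedded copy of $E'$ formed by $D(E')\subset H$ and its cylindrical end.

We can build $V$ by starting either from $H$ or from $D^d$. This gives proper functions $f_1,f_2:\widehat V\to[0,\infty)$, equal outside $V$ and at most 2 on $V$:

* $f_1$ has a Morse–Bott minimum along $B$ at level 0, and one further critical point $c\notin J$. Near $c$ it equals $1+q_\gamma$, where $\{\gamma\le0\}=N_0$.
* $f_2$ has a nondegenerate minimum $o$ at level 0, and the Morse–Bott critical manifold $B$ at level 1, with ascending manifold $J$.

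Choose gradient-like fields for both functions that are tangent to $J$ and radial on it.

Put $Z_1=\Sigma^kB$ and $Z_2=\Sigma^{k+3}B_+$. Fix $k\ge3$ so large that the stable maps of Proposition 2.1 are represented by maps of spaces after $k-1$ suspensions. Then take $l$ sufficiently large.

**Proposition 3.3.** *The function $F=f_1+Q$ on $\widehat V\times\mathbb R^m$ has a modification $G$ with exactly two critical points $a,b$. The Hessian at $b$ has $k+3$ negative eigenvalues and at least one positive eigenvalue.*

*For every $T>G(b)$ there is a modification $G_T$ of $G$, supported away from $J\times\mathbb R^m$ and with the same critical points, such that $G_T=G+T-G(b)$ near $b$.*

*Proof.* **Splitting $c$.** The cobordism $W^c$ of $q_\gamma+Q$ is contractible and has simply connected ends. By Proposition 2.1(a),
$$\partial_-W^c\simeq\Sigma^kS\simeq Z_1\vee Z_2.$$
Apply Lemma 3.2 to the inclusion of $Z_1$. We get $W^c=W_1\cup_YW_2$ with $W_1\simeq Z_2$. By (c), this equivalence lifts to a map $Z_2\to Y$ that is nullhomotopic in $W_2$. The resulting map $(CZ_2,Z_2)\to(W_2,Y)$ is a homology isomorphism, since
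$$H_*(W_2,Y)=H_*(W^c,W_1)=\widetilde H_{*-1}(W_1).$$
Apply Lemma 3.2 again, with $j=k+3$. We obtain a modification of $q_\gamma+Q$ with two critical points, $c_1\in W_1$ and $b\in W_2$.

Using Lemma 3.1, insert it in a small ball around $(c,0)$ that misses $J\times\mathbb R^m$, so that the old and new functions both exceed $1/2$ on this ball. Call the resulting function $F'$.

**Cancelling everything below $b$.** Let $W$ be the cobordism of $F$ given by the block $V\times D^k\times D^l$. Choose $\beta$ with $F'(c_1)<\beta<F'(b)$, and put
$$W_0=W\cap\{F'\le\tfrac12\},\qquad W'=W\cap\{F'\le\beta\}.$$
We have $H_*(W_0,\partial_-W)=H_{*-k}(B)$ and
$$H_*(W,W_0)=H_{*-k}(V,H)=\widetilde H_{*-k-1}(S).$$
The connecting homomorphism is $p_*$.

By excision, $H_*(W',W_0)\to H_*(W,W_0)$ is the map $H_*(W_1,\partial_-W^c)\to H_*(W^c,\partial_-W^c)$. This is the inclusion of the summand $\widetilde H_{*-1}(Z_1)$, which $p_*$ maps isomorphically onto the reduced homology of $B$. Hence $H_*(W',\partial_-W)$ is a single copy of $\mathbb Z$, in degree $k$.

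The end $\partial_-W\simeq V\times S^{k-1}$ is simply connected. We obtain $W'$ from a collar of it by attaching tubular neighbourhoods of $B\times D^k$ and of the block realising $CZ_1$. The dimensions of these two submanifolds do not depend on $l$. By van Kampen and general position, $W'$ and $\partial_+W'$ are simply connected.

Smale's theorem on minimal handle decompositions of simply connected cobordisms [Sm] now gives an adapted Morse function on $W'$ with one critical point $a$. Substituting it for $F'|_{W'}$ defines $G$.

**Raising $b$.** On $\{G\ge\beta\}$ we have $G=F'$. Use a gradient-like field there that equals the product field outside the small ball. It is tangent to $J\times\mathbb R^m$, so no orbit converging to $b$ meets that set.

On the level $W\cap\{G=\beta\}$ choose a cutoff $\chi$ that equals 1 near the descending set of $b$, and vanishes near $J\times\mathbb R^m$ and near the side of $W$. Extend $\chi$ to $\{G\ge\beta\}$: constantly along the orbits through this level, by 1 on $b$ and its ascending set, and by 0 elsewhere.

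Choose $\rho$ compactly supported in $(\beta,\infty)$, with $\rho'>-1$ and $\rho=T-G(b)$ near $G(b)$. Then $G_T=G+\chi\,\rho(G)$ has the required properties. ∎

Next let $U_2=\widehat V\setminus\{o\}$. Reparametrise $f_2$ to a proper function $\hat f:U_2\to\mathbb R$ that equals $f_2-1$ near the connected level $A=\{f_2=1\}$.

**Proposition 3.4.** *The function $\hat f+Q$ has modifications $g$, supported arbitrarily close to $A\times0$, with exactly one critical point. The critical value is 0, and the Hessian has $k+3$ negative eigenvalues and at least one positive eigenvalue.*

*Proof.* The block $N=\hat f^{-1}[-1,1]$ is $V$ minus an open ball, and $\partial_-N$ is the boundary of that ball. Since $\partial V\neq\emptyset$, the inclusion $N\to V$ has a homotopy section. This gives a homology isomorphism $(K,*)\to(N,\partial_-N)$.

The bundle $p^*E$ has a nowhere-zero section, so $\operatorname{Th}(p^*E)$ is a suspension $\Sigma Z'$. Let $W$ be the cobordism of $\hat f+Q$. It and its ends are simply connected. Consider
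$$(CZ',Z')\times(D^k,S^{k-1})\longrightarrow(K,*)\times(D^k,S^{k-1})\longrightarrow(W,\partial_-W).$$
The source is the cone pair on $Z'*S^{k-1}\simeq\Sigma^kZ'$. Proposition 2.1(b) supplies a map $Z_2\to\Sigma^kZ'$ for which the composite $(CZ_2,Z_2)\to(W,\partial_-W)$ is a homology isomorphism. Apply Lemma 3.2, choose the critical value to be 0, and apply Lemma 3.1. ∎

## 4. Symplectic tools

Let $\Lambda$ be the image of the zero section $L\subset T^*L$ under a Hamiltonian isotopy, and let $n=\dim L$. We write $\lambda$ for the Liouville form of any cotangent bundle, and $\Gamma_f$ for the graph of $df$. Fix a primitive of $\lambda|_\Lambda$. Its value at a point of $L\cap\Lambda$ is the *action* of that point.

### Charts

A *chart* $(U,f,\iota)$ for $\Lambda$ consists of a connected $n$-manifold $U$, a function $f$ on $U$, and a symplectic embedding $\iota:O\to T^*L$. Here $O\subset T^*U$ is open, is fibrewise convex, and contains the zero section $U$ and $\Gamma_f$. We require
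$$\iota^{-1}(L)=U,\qquad\iota^{-1}(\Lambda)=\Gamma_f.$$

If $f'$ is a modification of $f$ with $\Gamma_{f'}\subset O$, then a Hamiltonian isotopy supported in $\iota(O)$ replaces $\iota(\Gamma_f)$ by $\iota(\Gamma_{f'})$. To see this, interpolate linearly and cut off the Hamiltonian away from the swept set.

The closed form $\iota^*\lambda-\lambda$ has a primitive vanishing on $U$. So actions in a chart are critical values plus a constant, and such a modification does not change the constant.

Each chart has an integer *degree*, defined as follows. The vertical distribution determines a fibrewise universal cover of the Lagrangian Grassmannian bundle of $T^*L$. Fix a grading of $L$, that is, a lift of its tangent planes to this cover. The isotopy induces a grading of $\Lambda$. For $x\in U$, the path
$$t\mapsto d\iota\big(T_{t\,df_x}\Gamma_{tf}\big),\qquad 0\le t\le 1, \tag{1}$$
also transports the grading of $L$ to $\Lambda$. The degree is the difference between these two gradings. It is independent of $x$ and unchanged by modifications of $f$. For $\Lambda=\Gamma_h$ with the linear isotopy, the identity chart has degree 0.

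### The shear

On $T^*(U'\times\mathbb R^k)$, with $v\in\mathbb R^k$ and dual coordinate $\eta$, put
$$\sigma(x,\xi,v,\eta)=(x,\xi,v+\eta,\eta).$$
This symplectomorphism fixes the zero section pointwise and preserves $x$. It satisfies $\sigma^*\lambda-\lambda=d(|\eta|^2/2)$ and
$$\sigma\big(\Gamma_{f(x)-|v|^2}\big)=\Gamma_{f(x)+|v|^2}.\tag{2}$$
Thus, near $v=0$, precomposing a chart with $\sigma$ replaces $+|v|^2$ by $-|v|^2$ in its function.

In each $(v_i,\eta_i)$-plane, the old and new paths (1) join the same two lines and go opposite ways around $\mathbb{RP}^1$. So the degree changes by $k$ in absolute value. We fix the sign convention so that precomposing with $\sigma$ lowers the degree by $k$.

### Three lemmas

**Lemma 4.1 (realising a function in a chart).** *Let $(U,f,\iota)$ be a chart, let $A\subset f^{-1}(0)$ be a compact set containing all critical points of $f$, and let $X$ be gradient-like for $f$. Then $A$ has a compact neighbourhood $P$ with the following property.*

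*For every smooth $g$ with $Xg>0$ on the frontier of $P$, there is a modification $f'$ of $f$ with $\Gamma_{f'}\subset O$ whose critical points are exactly those of $g$ in $P$. Near these points $f'=\varepsilon g$ for some $\varepsilon>0$.*

*Proof.* Choose a compactly supported $\chi:U\to[0,1]$, equal to 1 near $A$, with $X\chi=0$ near $f^{-1}(0)$. This is possible because $X$ is transverse to that level outside $A$. Choose a compactly supported $\theta:\mathbb R\to\mathbb R$ with $\theta(s)=s$ for $|s|\le1$ and $-\nu\le\theta'<1$ elsewhere. Put
$$f_0=f-\delta\chi\,\theta(f/\delta).$$
Then $df_0=(1-\chi\theta')\,df+O(\delta)$. So $\Gamma_{f_0}\subset O$ if $\nu$, and then $\delta$, are small.

For small $\delta$ we also have the exact identity $Xf_0=(1-\chi\theta')Xf$. Hence $f_0$ vanishes on $P=\{\chi=1,\ |f|\le\delta\}$, while $Xf_0\geq 0$ everywhere and $Xf_0>0$ outside $P$.

Let $f'=f_0+\varepsilon\zeta g$, where $\zeta$ is a cutoff equal to 1 near $P$. On a fixed neighbourhood of the frontier of $P$, we have $Xf'>0$ for all $\varepsilon>0$. On the rest of $U\setminus P$ the same holds for small $\varepsilon$, by compactness. On $P$ we have $f'=\varepsilon g$. ∎

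For a compact set $A\subset f^{-1}(0)$, define the *membrane* and its boundary by
$$\Pi=\{t\,df_x:x\in A,\ 0\le t\le1\}\subset T^*U,\qquad \partial\Pi=A\cup df(A).$$

**Lemma 4.2 (constructing a chart).** *Suppose that $A$ is connected and contains the critical set of $f$, and that the rest of $A$ is a smooth submanifold of dimension at most $n-2$. Let $\iota$ be a symplectic embedding of a neighbourhood of $\partial\Pi$ into $T^*L$, under which $L$ and $\Lambda$ pull back to the zero section and $\Gamma_f$. Assume that:*

*(i) $\iota^*\lambda-\lambda$ is exact;*

*(ii) $d\iota$ extends to a fibrewise symplectic bundle map $T(T^*U)|_\Pi\to T(T^*L)$.*

*Then there is a chart over a neighbourhood of $A$, with function $f$, that agrees with $\iota$ near $\partial\Pi$.*

*Proof.* The form $\lambda$ vanishes on the manifold $\Pi\setminus\partial\Pi$, which has dimension less than $n$. By (i), the restriction of $\iota$ to this manifold lifts, near $\partial\Pi$, to an isotropic immersion into the contact manifold $T^*L\times\mathbb R$.

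Gromov's h-principle says that a formal isotropic immersion into a contact manifold, genuine near a closed set, is homotopic relative to that set to a genuine one [Gr, §3.4; CE, Ch. 7]. Apply it to the formal extension given by (ii), and project to $T^*L$. We get an isotropic immersion extending $\iota$. Since $\dim\Pi<n$, a generic isotropic perturbation, fixed near $\partial\Pi$, makes it an embedding that meets $L\cup\Lambda$ only along $\partial\Pi$.

The homotopy of formal immersions lifts to a homotopy of the bundle map in (ii). So the identification of symplectic normal bundles given near $\partial\Pi$ extends over the membrane. The relative isotropic neighbourhood theorem then extends $\iota$ to a symplectic embedding near $\Pi$. Its restriction to a small fibrewise convex neighbourhood is a chart. ∎

**Lemma 4.3 (merging two points).** *Let $L$ be simply connected, $n\ge3$, and $L\cap\Lambda$ finite. Suppose that distinct points $p,q\in L\cap\Lambda$ have equal action, and lie in charts of equal degree in which each Hessian has both a positive and a negative eigenvalue. Then a Hamiltonian isotopy of $\Lambda$ strictly reduces the number of intersection points.*

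*Proof.* **A common chart.** Identify the bases of the two charts with small neighbourhoods of $p$ and $q$ in $L$. Normalise their functions to vanish at these points. By the splitting lemma, each function has the form $f''(u)+v_1^2-v_2^2$. Its zero level contains the arc $\{u=0,\ v_1=v_2\ge0\}$.

Join these two short arcs to form an embedded arc $A\subset L$ from $p$ to $q$ that avoids the other intersection points. Extend the two germs to a function $f$ on a neighbourhood $U$ of $A$, vanishing on $A$ and critical only at $p$ and $q$. This only requires extending a nonzero conormal covector along the arc. Similarly, join the images of the two ends of $df(A)$ by an embedded arc in $\Lambda\setminus L$.

Let $\Pi_0\subset\Pi$ be the rectangle over a slightly shortened arc. Its short sides lie in the given charts. Form a loop $\ell$ of Lagrangian planes from $TL$ and $T\Lambda$ along the two arcs, and from the paths (1) along the short sides. Equality of degrees says that $\ell$ has Maslov index zero.

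In particular $\ell$ is orientable. So the identification of $\Gamma_f$ with $\Lambda$, given near the two ends, extends along the arc. By Weinstein's neighbourhood theorem, the two charts extend to an embedding $\iota$ near $\partial\Pi$ as in Lemma 4.2.

The period of $\iota^*\lambda-\lambda$ around $\partial\Pi$ is the difference of the two actions, so (i) holds. For (ii), extend $\iota$ continuously over $\Pi_0$, using $\pi_1L=1$. Trivialise the source and target bundles over this disc so that the planes $T\Gamma_{tf}$ are constant. Then $d\iota$ on $\partial\Pi_0$ is a loop in $Sp(2n,\mathbb R)$ that carries a fixed plane to $\ell$. This loop is contractible because $\ell$ has Maslov index zero. Lemma 4.2 gives a chart near $A$.

**Collapsing the arc.** Take $X$ and $P$ as in Lemma 4.1. Choose a continuous map $U\to U$, supported in $\operatorname{int}P$, that collapses $A$ to $p$ and restricts to a diffeomorphism $U\setminus A\to U\setminus\{p\}$. Transport $f$ and $X$ by it to $\bar f$ and $\bar X$. Then $\bar f$ is continuous, $\bar f(p)=0$, and $\bar X\bar f>0$ off $p$.

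We construct a smooth $g$ on $U$ with $\bar Xg>0$ off $p$. Choose smooth nondecreasing functions $\theta_i$, each vanishing near 0, such that the sets $\{\theta_i'>0\}$ cover $\mathbb R\setminus\{0\}$. For rapidly decreasing $\varepsilon_i>0$, the function
$$g_0=\sum_{i\geq 1}\varepsilon_i\,\theta_i(\bar f)$$
is smooth. It satisfies $\bar Xg_0\ge0$, with strict inequality where $\bar f\ne0$.

Next choose functions $\chi_i\ge0$, compactly supported in $U\setminus\{p\}$, with $\bar X\chi_i=0$ near $\bar f^{-1}(0)$, whose positivity sets cover $\bar f^{-1}(0)\setminus\{p\}$. Choose $\delta_i>0$ so small that
$$g=g_0+\sum_{i\geq 1}\delta_i\chi_i\bar f$$
converges smoothly and $\delta_i|\bar f\,\bar X\chi_i|\le2^{-i-1}\bar Xg_0$. Then, off $p$,
$$\bar Xg\ge\tfrac12\bar Xg_0+\sum_i\delta_i\chi_i\,\bar X\bar f>0 .$$
Since $\bar X=X$ on the frontier of $P$, Lemma 4.1 replaces $p$ and $q$ by at most one point. ∎

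## 5. Proof of Theorem A

We use the data of Section 3. The shear $\sigma$ acts in the $k$ variables $y_-$. Put $h_i=f_i+|y|^2$ on $\widehat V\times\mathbb R^m$.

**Step 1: the manifold.** By (2), $\sigma(\Gamma_G)$ is a compactly supported Hamiltonian deformation of $\Gamma_{h_1}$. Choose $C_0>1$ so that the two agree over $\{h_1\ge C_0\}$. Fix $T>\max(C_0+2,\,G(b))$.

The Lagrangian $\sigma(\Gamma_{G_T})$ is also a compactly supported Hamiltonian deformation of $\Gamma_{h_1}$. Choose $C>T$ so that this isotopy is supported over $\{h_1<C\}$.

Let $L_i=\{h_i\le C\}$. Glue $\partial L_1$ to $\partial L_2$ by the diffeomorphism that fixes $x\in\widehat V$ and rescales $y$. Let
$$L=L_1\cup L_2,$$
using the gradient-like flows as collars. Define $h=h_1$ on $L_1$ and $h=2C-h_2$ on $L_2$. The critical set of $h$ in $L_2$ consists of a maximum $a^*$ and a copy $B^*$ of $B$ at level $2C-1$.

The manifold $L$ is closed and simply connected. Its dimension $n=d+k+l$ can be any sufficiently large integer. The projection $L\to\widehat V\simeq K$ restricts to a homotopy equivalence on $L_1$. Thus $K$ is a homotopy retract of $L$, and
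$$\operatorname{cat}(L)\ge\operatorname{cat}(K)>r.$$

**Step 2: the lower half.** Let $\Lambda_1$ equal $\sigma(\Gamma_{G_T})$ over $L_1$ and $\Gamma_h$ over $L_2$. It is Hamiltonian isotopic to $L$, and
$$L\cap\Lambda_1=\{a,b,a^*\}\cup B^*.$$
Normalise the primitive to equal $h$ over $L_2$. Then $b$ has action $G_T(b)=T$. The shear gives a chart at $b$ of degree $-k$, with function $G_T$.

**Step 3: equalising the actions.** The descending manifold of $B^*$ projects into $J$, and it meets no other critical point above level 0. The functions $G_T$ and $G$ agree for $x$ near $J$, and $\sigma$ preserves $x$. Therefore $\Lambda_1=\Gamma_h$ over a neighbourhood of the part of this descending manifold where $h\ge T-1$.

The usual rearrangement of critical values, as at the end of the proof of Proposition 3.3, gives a function $u$ supported in that neighbourhood such that:

* $u$ is constant near $B^*$;
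* $h+u$ has the same critical set as $h$;
* $h+u=T$ on $B^*$.

Let $\tau_s$ be fibrewise translation by $s\,du$, and put $\Lambda_2=\tau_1(\Lambda_1)$. The intersection set is unchanged, and $b$ and $B^*$ now both have action $T$.

**Step 4: replacing $B^*$ by a point.** Consider the function $-(\hat f+Q)$ on $U_2\times\mathbb R^m$, and its membrane $\Pi$ over $A\times0$. This membrane has dimension $d<n$ and is fixed by $\sigma$. By (2), the map $\iota_0=\sigma^{-1}$, regarded near $\Pi$ as a map into $T^*L_2$, is a chart for $\Lambda_1$ of degree $k$.

The two edges of $\partial\Pi$ meet along $B^*$, near which $\tau_s$ is the identity. Define $\iota=\iota_0$ near the edge in the zero section, and $\iota=\tau_1\iota_0$ near the other edge. Their images meet $L\cap\Lambda_2$ only in $B^*$. So $\iota$ is an embedding near $\partial\Pi$, under which $L$ and $\Lambda_2$ pull back to the zero section and the graph.

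We check the two conditions of Lemma 4.2. Condition (i) holds because $\tau_1^*\lambda-\lambda$ has the primitive $u-u(B^*)$, which vanishes near $B^*$. For (ii), choose a continuous function $s:\Pi\setminus B^*\to[0,1]$ that equals 0 near the first edge and 1 near the second. At $z\in\Pi$ use the symplectic linear map $d_z(\tau_s\iota_0)$ with the parameter frozen at $s=s(z)$. Near $B^*$ this is just $d\iota_0$.

We obtain a chart for $\Lambda_2$ over a neighbourhood of $A\times0$. Its degree is $k$, as one computes near $B^*$.

Let $P$ be given by Lemma 4.1 for this chart. Take $g$ from Proposition 3.4 with support in $\operatorname{int}P$, and apply Lemma 4.1 to $-g$. We get a Lagrangian $\Lambda_3$ with
$$L\cap\Lambda_3=\{a,b,b^*,a^*\}.$$
The new point $b^*$ has action $T$. It lies in a chart of degree $k$ whose function is locally $-\varepsilon g$.

**Step 5: merging $b$ and $b^*$.** The Hessian at $b$ has $k+3$ negative eigenvalues and a positive one. Split off $k$ negative squares and precompose the chart with $\sigma^{-1}$ in those variables. This gives a chart at $b$ of degree 0, and the Hessian still has eigenvalues of both signs.

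The Hessian at $b^*$ has $k+3$ positive eigenvalues and a negative one. Split off $k$ positive squares and precompose with $\sigma$. This gives a chart of the same kind at $b^*$.

Lemma 4.3 now produces a Hamiltonian image of $L$ that meets $L$ in at most three points.

Finally, $H^4(L;\mathbb F_2)\neq0$, since $K$ is a homotopy retract of $L$. Poincaré duality gives a nonzero product of two classes of positive degree. By the cup-length bound, there are at least three intersection points. ∎

## 6. Transverse intersections

Let $R=\mathbb Z[\pi]$, where $\pi$ is the relevant fundamental group. A *complex* is a finite based free chain complex over $R$, and $|D|$ is its total rank. *Equivalent* means simple homotopy equivalent. An *elementary complex* is $R\xrightarrow{1}R$ in two adjacent degrees. The next lemma is standard; we include the proof to keep track of degrees.

**Lemma 6.1.** *Let $C,D$ be equivalent complexes in degrees $[a,b]$, with $a<b$. There are sums $T,T'$ of elementary complexes in these degrees and an isomorphism $C\oplus T\cong D\oplus T'$. In each degree its matrix is a product of elementary matrices and diagonal matrices with entries in $\pm\pi$.*

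*Proof.* Add elementary complexes to $C$ to make the equivalence $C\to D$ surjective in all degrees above $a$. It is then surjective in degree $a$ too. Its kernel is contractible, so it splits off as a complex. The kernel is a sum of identity complexes on stably free modules. After further stabilisation we obtain $C\oplus T\cong D\oplus T'$.

The alternating sum of the Whitehead torsions of the matrices of this isomorphism is zero. Changing the basis of a summand $R^s\xrightarrow{1}R^s$ by the same matrix in both degrees changes two adjacent torsions equally. So we can make all the torsions zero, starting from degree $a$. A final stabilisation gives matrices of the stated form. ∎

We use the handle moves from the proof of the s-cobordism theorem [K]. They apply to a closed connected $n$-manifold, or to a cobordism whose ends are connected and include by isomorphisms on $\pi_1$, with $n\geq 6$:

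* births add elementary complexes;
* slides, with changes of lifts and orientations, realise the basis changes above in degrees $3,\dots,n-3$;
* the Whitney trick cancels an elementary summand lying in those degrees.

**Proposition 6.2.** *Let $Y$ be a compact connected $n$-dimensional handlebody with handles of index at most 3, where $n\ge9$. Suppose its handle complex is equivalent to a complex $D$ in degrees $[0,3]$. Then $Y\cong V\times D^3$ for a compact manifold $V$. There is a proper Morse function $f\ge0$ on $\widehat V$, with $V$ as a block, such that $f-|y|^2$ on $\widehat V\times\mathbb R^3$ has a Morse modification with exactly $|D|$ critical points.*

*Proof.* We construct $V$ handle by handle. Suppose the preceding handles form $V'\times D^3$, where $V'$ has dimension $v=n-3\ge6$ and handles of index at most 3. Let the next handle have index $i\le3$.

The pair $(V',\partial V')$ is 2-connected, and $V'\times D^3$ is 5-connected relative to its boundary. So the attaching sphere is homotopic within $\partial(V'\times D^3)$ to a sphere in $\partial V'\times0$. By general position it is isotopic to an embedded sphere there. Its framing reduces to a framing in $\partial V'$, because $O(n-i)/O(v-i)$ is $(v-i-1)$-connected and $2i\le v$. This completes the induction.

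Let $f$ correspond to the resulting handle decomposition of $V$. The cobordism of $f-|y|^2$ has ends homotopy equivalent to $V\times S^2$ and $\partial V$. Both are connected and include by isomorphisms on $\pi_1$. Its handles have indices in $[3,6]\subset[3,n-3]$, and its handle complex is equivalent to $D$ shifted by 3.

Apply Lemma 6.1. Create $T$, perform the slides, and cancel $T'$. Exactly $|D|$ handles remain. ∎

**Proof of Theorem B.** Every Hamiltonian image of the zero section has a generating function quadratic at infinity [LS, Si]. This gives the lower bound.

For the upper bound, take a function that realises $\operatorname{Morse}_{st}(L)$. Its handle complex, shifted by the index of the quadratic form, is a complex $D$ equivalent to the cellular complex of the universal cover of $L$. This follows by using a large block $L\times D^k\times D^l$; see also [D, EG].

We may assume that $D$ lies in degrees $[0,n]$. Indeed, if its lowest degree $i$ is negative, then $D_{i+1}\to D_i$ is split surjective. Whitehead's folding trick moves $D_i$ to degree $i+2$, preserving both $|D|$ and the equivalence class. Degrees above $n$ are treated dually.

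Apply Lemma 6.1 to $D$ and the complex of an ordered handle decomposition of $L$. Create $T$, realise the basis changes in degrees $3,\dots,n-3$, and cancel the summands of $T'$ lying in those degrees. The resulting decomposition has the following properties:

* there are exactly $\operatorname{rank}D_i$ handles of index $i$ for $4\le i\le n-4$;
* the handles of index at most 3 form a handlebody $Y_-$ whose complex is equivalent to $D_{\le3}$;
* the handles of index at least $n-3$, turned upside down, form a handlebody $Y_+$ whose complex is equivalent to the dual of $D_{\ge n-3}$.

Proposition 6.2 gives functions $f_\pm$, and modifications $G_\pm$ of $f_\pm-|y|^2$. Identify $Y_\pm$ with sublevel sets of $f_\pm+|y|^2$, so large that they contain the projected supports of the corresponding sheared isotopies.

Choose a Morse function $h$ on $L$ that equals $f_-+|y|^2$ on $Y_-$, equals $\mathrm{const}-f_+-|y|^2$ on $Y_+$, and has one critical point for each middle handle. Replace $\Gamma_h$ by $\sigma(\Gamma_{G_-})$ over $Y_-$ and by $\sigma^{-1}(\Gamma_{-G_+})$ over $Y_+$. By (2), this is a Hamiltonian deformation. The result meets $L$ transversely in $|D|=\operatorname{Morse}_{st}(L)$ points. ∎

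**Proof of Corollary C.** We use direct powers of a perfect group, as in [CGK, O2]. Let $\pi=SL(2,5)^r$. The $r$ projections are distinct homomorphisms to a group of order 120, so $\pi$ needs at least $\log_{120}r$ generators.

A simple $\overline{\mathbb F}_p[\pi]$-module $S$ is a tensor product of simple modules for the factors. A trivial factor has $H^1=H^2=0$, because $SL(2,5)$ has vanishing first and second integral homology. A nontrivial factor has $H^0=0$. By Künneth, $\dim H^i(\pi;S)$ is bounded for $i\le2$, independently of $r$, $p$ and $S$.

Swan's theorem on minimal resolutions [Sw] implies the following for finite groups. If $\dim H^i(\pi;S)\le A\dim S$ for $i\leq 2$ and all simple modules $S$ in all positive characteristics, then there is an exact sequence
$$R^c\to R^b\to R\to\mathbb Z\to0$$
with $b$ and $c$ bounded in terms of $A$ alone. In our case $b$ and $c$ are therefore bounded independently of $r$.

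By Wall's realisation theorem [W], the complex $D=(R^c\to R^b\to R)$ is chain homotopy equivalent to the cellular complex of a finite complex of dimension at most 3 with fundamental group $\pi$. Adding 2-cells and 3-cells makes the equivalence simple. Let $Y$ be a regular neighbourhood of this complex in $\mathbb R^n$, and let $L$ be its double.

Then $\pi_1L=\pi$, so $\operatorname{Morse}(L)\ge\log_{120}r$. Applying Proposition 6.2 and the shear to both halves of $L$ gives a transverse Hamiltonian deformation with $2(1+b+c)$ intersection points. ∎
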